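\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\cF{\mathcal{F}}
\newcommand\cH{\mathcal{H}}
\newcommand\cS{\mathcal{S}}
\newcommand\cT{\mathcal{T}}
\newcommand\cW{\mathcal{W}}
\newcommand\CC{\mathbb{C}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\bD{\mathbf{D}}
\newcommand\oS{\overline{\Sigma}}
\newcommand\Mod{\operatorname{Mod}}
\newcommand\Pic{\operatorname{Pic}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\Hom{\operatorname{Hom}}

\begin{document}

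\title[Strata of differentials with symmetry]{Spin bordism and the components of strata of differentials with symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite group and $\chi$ a character of $G$. Curves with a $G$-action and a $\chi$-eigenform of given signature form a stratum. We classify the non-hyperelliptic connected components of this stratum whenever the quotient genus exceeds a bound depending only on $G$. The complete invariant is a twisted spin bordism class, which combines the Schur invariant of the cover with generalized spin parities. We also prove that this class extends to log twisted differentials, so that the components remain separated on the boundary.
\end{abstract}

\keywords{Abelian differential, group action, spin bordism, log twisted differential}
\subjclass[2020]{14H10 (primary), 32G15, 57K20 (secondary)}

\maketitle
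\tableofcontents

\section{Introduction}\label{sec:intro}

Let $\cH(\mu)$ be the stratum of abelian differentials of genus $g$ whose zeros have orders $\mu$. By Kontsevich and Zorich (\cite{KZ}), its connected components are distinguished by hyperellipticity and by the parity of a spin structure. D.~Chen and Q.~Chen (\cite{CC}) enlarged $\cH(\mu)$ to a moduli space of log twisted differentials, and proved that the parity survives on its boundary.

Many natural spaces of differentials are strata with a symmetry. Hyperelliptic loci and strata of $k$-differentials are of this kind. So are the loci of Galois covers of strata of abelian and quadratic differentials, which are the basic examples of $\operatorname{GL}^+(2,\RR)$-orbit closures. In this paper we determine what replaces the spin parity for an arbitrary finite symmetry group, and show that in large genus there is no further invariant.

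\subsection{Strata of eigenforms}\label{ss:intro-strata}

Fix a finite group $G$, a character $\chi: G \to \CC^*$ of order $k$, and a genus $g \geq 2$. Fix integers $\mu = (m_1,\ldots,m_n)$ with sum $k(2g-2)$, and conjugacy classes $c_1,\ldots,c_n$ of $G$ with
\[
\chi(c_j) = e^{2\pi i m_j/k}.
\]
We allow $m_j = 0$ and $c_j = 1$. If $k = 1$, we assume that all $m_j \geq 0$. Write $\bD$ for this collection of data.

The {\em stratum of eigenforms} $\cH(\bD)$ parameterizes pairs $(X \to C, \omega)$ such that
\begin{enumerate}
\item $(C,p_1,\ldots,p_n)$ is a smooth marked curve of genus $g$;
\item $X \to C$ is a connected $G$-cover, unramified away from the markings, with local monodromy $c_j$ at $p_j$;
\item $\omega$ is a meromorphic differential on $X$ with $x^*\omega = \chi(x)\,\omega$ for all $x \in G$, and the $k$-differential $\omega^k$ on $C$ has divisor $\sum m_j p_j$.
\end{enumerate}
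The form $\omega$ is holomorphic exactly when all $m_j > -k$. We call a component of $\cH(\bD)$ {\em hyperelliptic} if, after the markings of order zero are forgotten, it lies over a hyperelliptic component of the stratum of $k$-differentials.

\subsection{The bordism class and connected components}\label{ss:intro-bordism}

A principal $G$-bundle $P$ determines a flat line bundle $L = (P \times \CC)/G$, where $G$ acts on $\CC$ by $\chi$. A {\em $\chi$-spin manifold} is an oriented manifold $V$ together with a principal $G$-bundle $P$ and a spin structure on $TV \oplus L$. Closed $\chi$-spin surfaces up to bordism form a finite abelian group $\Omega^\chi(G)$.

Let $\Sigma$ be the complement in $C$ of small disks around the markings. An eigenform is an isomorphism $T\Sigma \cong L$. Since $\det(L \oplus L)$ has the square root $L$, the eigenform makes $\Sigma$ a $\chi$-spin surface. Up to isomorphism, its $j$-th boundary circle $S_j$ depends only on $c_j$ and on $m_j$ modulo $2k$.

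Let $I \subset \Omega^\chi(G)$ be the subgroup generated by the mapping tori of the automorphisms of the $S_j$. Such an automorphism is given by an element of $G$ centralizing the local monodromy, and a sign. Define
\[
\cB(\bD) = \{\text{bordism classes of $\chi$-spin surfaces with boundary } \textstyle\bigsqcup S_j\}/I,
\]
where bordisms are relative to the boundary and $I$ acts by disjoint union. If this set is non-empty, it is a torsor under $\Omega^\chi(G)/I$. Every eigenform has a {\em bordism class} in $\cB(\bD)$.

\begin{thm}\label{thm:main}
For every finite group $G$ there is an integer $g_0(G)$ with the following property. For all data $\bD$ with $g \geq g_0(G)$, the bordism class is a bijection
\[
\{\text{non-hyperelliptic connected components of } \cH(\bD)\} \longrightarrow \cB(\bD).
\]
These sets are non-empty if and only if $c_1\cdots c_n$ is trivial in $G/[G,G]$. In that case they have $|\Omega^\chi(G)/I|$ elements.
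\end{thm}

The order of $\Omega^\chi(G)$ is computed in Proposition~\ref{prop:order}. For example, if $\chi = 1$, all $c_j = 1$ and all $m_j$ are even, then there are exactly
\[
2 \cdot |\Hom(G,\ZZ/2)| \cdot |H_2(G;\ZZ)|
\]
non-hyperelliptic components. Parities also occur when the differential on the quotient has none, see Section~\ref{ss:examples}.

\begin{remark}
The bound $g_0(G)$ is independent of $\mu$ and of the number of markings, but our proof does not make it explicit. We do not treat small quotient genus or the hyperelliptic components.
\end{remark}

\subsection{Log twisted eigenforms}

For holomorphic signatures, one can place the log twisted differentials of \cite{CC} on admissible $G$-covers. This gives a category $\cH^\dagger(\bD)$ of {\em log twisted eigenforms} containing $\cH(\bD)$. Its objects need not be smoothable.

\begin{thm}[Theorem~\ref{thm:log}]\label{thm:intro-log}
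In every genus, the bordism class extends to log twisted eigenforms and is locally constant in families. Hence there is a decomposition into open and closed parts
\[
\cH^\dagger(\bD) = \bigsqcup_{b \in \cB(\bD)} \cH^\dagger(\bD)^b .
\]
For $g \geq g_0(G)$, each part contains exactly one non-hyperelliptic component of $\cH(\bD)$.
\end{thm}

\subsection{Related works and comparison}

If $\chi$ is injective, then $\cH(\bD)$ is a stratum of primitive $k$-differentials. Following \cite{KZ, Lanneau, CG}, the classification of their components was completed by Apisa and Aygun (\cite{AA}). We use \cite{KZ} and \cite{AA} as inputs. Calderon and Salter (\cite{CS}) determined the monodromy of strata of abelian differentials. Aulicino, Calderon, Matheus, Salter and Schmoll (\cite{ACMSS}) then classified components of loci of cyclic translation covers, which is the case of cyclic $G$ and trivial $\chi$.

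Without a differential, $G$-covers of large genus are classified by Schur invariants. This is due to Livingston (\cite{Livingston}) and Dunfield and Thurston (\cite{DT}), and in the branched case to Catanese, L\"onne and Perroni (\cite{CLP}), see also \cite{Samperton}. Section~\ref{sec:spin} adapts the handle argument of \cite{Livingston, DT}. The treatment of framings as tangential structures follows Randal-Williams (\cite{RW}).

The geometric step is an analogue of the theorem of \cite{CS} for all $k \geq 2$, proved in Section~\ref{sec:marked}. We pinch so many curves that the remaining piece has bounded genus and many poles of the same order. Such a piece is controlled by the Abel--Jacobi map, an idea that goes back to Dolgachev and Libgober (\cite{DL}) and was applied to quadratic differentials by Walker (\cite{Walker}). The gluing we use is the residue-free case of the plumbing in \cite{BCGGM}.

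For trivial $G$, the separation of the spin components on the log boundary is the theorem of \cite{CC}, proved there with orbifold spin bundles. We use Kato--Nakayama spaces instead.

\subsection{Conventions and notations}

We work over $\CC$. Surfaces are oriented, and curves on them are simple and closed. We write $\oS$ for a closed surface of genus $g$ with $n$ markings, $\Sigma$ for the complement of disks around the markings, $\cT_{g,n}$ for the Teichm\"uller space, and $\Mod$ for the pure mapping class group. Log structures are fine and saturated.

\section{Winding numbers}\label{sec:winding}

In this section we translate the classification into a question about mapping class groups.

\subsection{Winding functions}

Put $\theta_j = 1 + m_j/k$. A {\em winding function} is a real cohomology class $\psi$ of degree one on the unit tangent bundle of $\Sigma$, with value $1$ on the fiber. For an oriented curve $c$, we write $\psi(c)$ for the value on its tangent lift. We require the value $\theta_j$ on a small positive loop around $p_j$. Winding functions form an affine space $\cW$ over $H^1(\oS;\RR)$. They have the following standard properties (\cite{HJ}).
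\begin{enumerate}
\item[(W1)] If $R \subset \Sigma$ is a subsurface lying on the left of its boundary, then the sum of $\psi$ over $\partial R$ is the Euler characteristic of $R$.
\item[(W2)] For a Dehn twist $T_c$ we have $\psi(T_c d) = \psi(d) + \langle d,c\rangle \psi(c)$.
\item[(W3)] The {\em holonomy} $e^{2\pi i \psi}$ is a character of $H_1(\Sigma;\ZZ)$.
\end{enumerate}
We call a curve $c$ {\em fractional} if $\psi(c) \notin \ZZ$. We call $\psi$ {\em primitive} if its holonomy has order exactly $k$.

\subsection{Marked strata}\label{ss:marked-def}

On a marked curve $C$, the bundle $\omega_C^{k}(-\sum m_jp_j)$ has degree zero, so it has a unique flat unitary connection. A flat section is a multivalued $k$-differential $q$, and $|q|^{2/k}$ is a flat metric. Up to scale, it is the only conformal flat metric with these singularities. The total geodesic curvature, divided by $2\pi$, is a winding function. We obtain a real analytic map
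\[
\Psi: \cT_{g,n} \to \cW,
\]
and the monodromy of $q$ is $e^{2\pi i k\Psi}$. The {\em marked stratum} of $\psi$ is $\cT(\psi) = \Psi^{-1}(\psi)$.

The preimage in $\cT_{g,n}$ of the projectivized stratum of primitive $k$-differentials is the disjoint union of the $\cT(\psi)$ with $\psi$ primitive. We call a component of $\cT(\psi)$ hyperelliptic if it lies over a hyperelliptic component.

\begin{definition}
A {\em type} is a pair $(\psi,\rho)$, where $\psi \in \cW$ and $\rho: \pi_1(\Sigma) \to G$ is a surjection up to conjugation, with local monodromies $c_j$, such that $\chi \circ \rho = e^{2\pi i\psi}$.
\end{definition}

A $k$-differential pulls back to the $k$-th power of a $\chi$-eigenform exactly when its holonomy is $\chi\circ\rho$, and the eigenform is then unique up to a scalar. Thus, as topological spaces,
\begin{equation}\label{equ:quotient}
\cH(\bD)/\CC^* = \Big(\bigsqcup_{\text{types } (\psi,\rho)} \cT(\psi)\Big)\Big/\Mod .
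\end{equation}

For fixed $\rho$, homotopy classes of isomorphisms $T\Sigma \cong L$ form a torsor under $H^1(\Sigma;\ZZ)$. So do the winding functions with holonomy $\chi\circ\rho$ and unrestricted boundary values. Measuring the rotation of tangent vectors against the flat connection of $L$ identifies these two torsors. Hence every type determines a $\chi$-spin structure on $\Sigma$, and a class in $\cB(\bD)$.

\section{Marked strata}\label{sec:marked}

In this section we show that marked strata are connected, apart from their hyperelliptic components.

\subsection{Statements and results}

\begin{thm}\label{thm:marked}
Let $g \geq 26k$, and let $\psi$ be a primitive winding function. Then $\cT(\psi)$ has exactly one non-hyperelliptic component.
\end{thm}

We use the following known results, all valid for $g \geq 5$ and non-zero orders $m_j$.
\begin{enumerate}
\item[(K1)] A stratum of primitive $k$-differentials, holomorphic if $k=1$, has one non-hyperelliptic component unless $k$ is odd and all $m_j$ are even. In that case it has two, distinguished by the Arf invariant of $k\psi$ modulo $2$ (\cite{KZ} and \cite[Theorem 1.1]{AA}).
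\item[(K2)] For $k=1$, the monodromy group of a non-hyperelliptic component is the full stabilizer of $\psi$ in the mapping class group (\cite[Theorem A]{CS}).
\item[(K3)] For $k=1$, integral winding functions form one $\Mod$-orbit unless all $m_j$ are even. In that case they form two, distinguished by the Arf invariant (\cite{Kawazumi}).
\end{enumerate}
For $k \geq 2$ we will construct a canonical component of $\cT(\psi)$, and then apply (K1). The proof is completed in Section~\ref{ss:marked-proof}.

\subsection{Strata with many equal orders}

\begin{proposition}\label{prop:many}
Suppose that $g \geq 2$, and that at least $2g+3$ of the orders $m_j$ equal the same non-zero integer $m$. Then for every $\psi \in \cW$, the space $\cT(\psi)$ is connected and surjects onto $\cT_g$.
\end{proposition}

\begin{proof}
Let $d \geq 2g+3$ be the number of markings of order $m$. Fix a curve $C$ and the set $Q \subset C$ of the other markings. Let $\Delta \subset \Sym^d C$ consist of the divisors that are non-reduced or meet $Q$, and let $U$ be its complement. The Abel--Jacobi map $a: U \to \Pic^d C$ is a surjective submersion with connected fibers $|A| \smallsetminus \Delta$. We claim that for {\em every} fiber $F$ the sequence
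\begin{equation}\label{equ:exact}
\pi_1(F) \to \pi_1(U) \to \pi_1(\Pic^d C) \to 1
\end{equation}
is exact. For a general fiber this is \cite[Lemma 1.5]{Nori}, which applies to any smooth surjection of smooth varieties with connected fibers. It is therefore enough to show that the image of $\pi_1(F)$ is locally constant.

A divisor in the singular locus of $\Delta$ contains $3x$, $2x+2y$, $2x+p$ or $p+p'$, with $x,y \in C$ and $p,p' \in Q$. Since $d - 4 \geq 2g-1$, these divisors have codimension at least two in each $|A|$. At any other point of $\Delta$ there are at least $d-2$ freely moving simple points, and no non-zero holomorphic form vanishes at all of them. So $\Delta \to \Pic^d C$ is a submersion there.

Consequently a general line $\ell \subset |A|$ meets $\Delta$ transversally at smooth points. The same holds for nearby lines in nearby fibers, and the punctured lines $\ell \smallsetminus \Delta$ form a locally trivial family. By Zariski's theorem, the fundamental group of each punctured line surjects onto that of its fiber. This proves the claim.

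By \eqref{equ:exact}, the lift $\tilde a$ of $a$ to the universal covers has non-empty connected fibers. The universal cover of $U$ is the fiber of the forgetful map $\cT_{g,n} \to \cT_{g,n-d}$. On this fiber, $e^{2\pi i k\Psi}$ is the unitary character of
\[
\omega_C^k \otimes A^{-m}\Big(-\sum_{p_j \in Q} m_jp_j\Big).
\]
As a function of $A$, this is a covering map from $\Pic^d C$ to the character torus. Hence $\Psi$ agrees on this fiber with $\tilde a$, up to a diffeomorphism of the targets.

It follows that $\cT_{g,n} \to \cT_{g,n-d} \times \cW$ is a surjective submersion with connected fibers. The preimage of $\cT_{g,n-d} \times \{\psi\}$ is therefore connected, and it surjects onto $\cT_{g,n-d}$.
\end{proof}

\subsection{Good curves}

Let $S$ be a compact connected surface with non-empty boundary, and let $\psi$ be a winding function on $S$ with values in $\frac1k\ZZ$. An oriented non-separating curve $c$ is {\em good} if
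\[
0 < \psi(c) < 1.
\]
Let $\Gamma(S)$ be the graph whose vertices are the isotopy classes of good curves. Two vertices are adjacent if they have disjoint representatives with connected complement.

A {\em reservoir} at a boundary circle $\partial$ of $S$ is a subsurface $R$ of genus three with one boundary circle, together with an arc joining $R$ to $\partial$. Write $R^+$ for a regular neighborhood of the union of $R$, the arc and $\partial$.

\begin{lemma}\label{lem:reservoir}
If $\partial$ is fractional, then $R^+$ contains a good curve.
\end{lemma}

\begin{proof}
The holonomy has cyclic image, so for a suitable geometric basis of $R$ it is trivial on the first two handles. By (W2) and the Euclidean algorithm, each of these handles contains a non-separating curve with $\psi = 0$. By (W1), a band sum of the two curves has $\psi = \pm1$. Take a curve in the two handles that meets this band sum once, and twist it about the band sum. We obtain non-separating curves $d \subset R$ with every integer value of $\psi$.

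For such a $d$, choose a pair of pants in $R^+$ bounded by $\partial$, $d$ and a third curve $c$, and lying on the left of all three. Then $c$ is non-separating and $\psi(c) = -1-\psi(\partial)-\psi(d)$. This lies in $(0,1)$ for a suitable value of $\psi(d)$.
\end{proof}

\begin{proposition}\label{prop:graph}
If $S$ has genus at least $10$ and non-trivial holonomy, then $\Gamma(S)$ is non-empty and connected.
\end{proposition}

\begin{proof}
There are two cases.

\medskip\noindent
{\bf Some boundary circle $\partial$ is fractional.} Here we only assume that the genus is at least $9$. By (W1) there is a second fractional boundary circle $\partial'$. If $R$ and $R'$ are disjoint reservoirs at $\partial$ and $\partial'$, then each good curve in $R^+$ is adjacent to each good curve in $R'^+$. So the good curves in $R^+$ lie in a single component $\gamma(R)$ of $\Gamma(S)$.

Two disjoint reservoirs at $\partial$ are both disjoint from some reservoir at $\partial'$, and thus give the same component. The graph of reservoirs at $\partial$, with edges given by disjointness, is connected in genus at least $7$ (\cite{Putman}, extending \cite{HV}). Hence $\gamma(R)$ is independent of $R$. Finally, every good curve is disjoint from some reservoir $R$ at $\partial$, and so lies in $\gamma(R)$.

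\medskip\noindent
{\bf No boundary circle is fractional.} Let $c$ be a fractional non-separating curve. The first case applies to $S$ cut along $c$. So the good curves of the cut surface lie in one component $\gamma(c)$ of $\Gamma(S)$. If $c$ is good, then $c \in \gamma(c)$. We must show that $\gamma(c)$ is independent of $c$.

If $c$ and $c'$ are disjoint with connected complement, then this complement contains a good curve by Lemma~\ref{lem:reservoir}. Thus $\gamma(c) = \gamma(c')$.

Suppose next that fractional curves $a$ and $b$ meet once. Choose a handle disjoint from them with trivial holonomy. Together with $a \cup b$ it spans a subsurface of genus two, in which we extend $a,b$ to a chain $x,a,b,y$. Modulo the homology of the extra handle, $[x] = \pm[b]$ and $[y] = \pm[a]$. So $x$ and $y$ are fractional, and the previous paragraph gives
\[
\gamma(a) = \gamma(y) = \gamma(x) = \gamma(b).
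\]

The holonomy is non-trivial, and it is trivial on the boundary. So every geometric symplectic basis of $S$ contains a fractional curve, and all its fractional curves give the same component.

The mapping class group acts transitively on such bases. For a given basis, it is generated by twists $T_d$ such that $d$ meets each basis curve at most once, and the basis curves met by $d$ are pairwise disjoint (\cite[Corollary 4.16]{FM}). For basis curves $x$ and $y$, the curves $x$ and $T_d^{\pm1}y$ are then equal, or meet once, or are disjoint with connected complement. Thus a basis and its image under $T_d^{\pm1}$ give the same component. Any two bases are joined by a sequence of such steps, and every non-separating curve belongs to a basis. This finishes the proof.
\end{proof}

\subsection{Gluing along cones}\label{ss:gluing}

In this subsection and the next, assume that $k \geq 2$, $g \geq 26k$, and $\psi$ is primitive. A {\em system} is a set $M$ of disjoint good curves in $\Sigma$ with connected complement. Put $N = g-10$. We glue only along systems with
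\[
N-2 \leq |M| \leq N+3.
\]

A {\em hull} of $M$ is a genus zero subsurface $Y \subset \Sigma$ whose boundary consists of $M$ and one further oriented curve $c_Y$, and which lies on the right of all these curves. One obtains it by joining the right sides of the curves of $M$ by a tree. By (W1),
\[
\psi(c_Y) = \sum_{c \in M}(1-\psi(c)) - 1 > 0.
\]
We call $M$ {\em regular} if this number is not an integer. If $M$ is not regular, then adding or removing any one curve makes it regular.

Let $M$ be regular. The complement $Z = \oS \smallsetminus Y$ is connected, of genus $g - |M|$ between $7$ and $12$. Collapse each boundary curve $c$ of $Y$ and of $Z$ to a marking. This marking has $\theta = \psi(c)$ on $Y$, and $\theta = -\psi(c)$ on $Z$. The function $\psi$ restricts to winding functions $\psi_Y$ and $\psi_Z$.

Since $Y$ has genus zero, $\cT(\psi_Y)$ is a whole Teichm\"uller space. On $M$ the function $\psi$ takes at most $k-1$ values, and $|M| > 26(k-1)$. So $Z$ has at least $27$ poles of equal order, and $\cT(\psi_Z)$ is non-empty and connected by Proposition~\ref{prop:many}.

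At a marking with $\theta \notin \ZZ$, termwise integration of $q^{1/k}$ gives a coordinate $w$ with $q^{1/k} = d(w^{\theta})$. This coordinate can be chosen continuously in families. A punctured neighborhood of the marking is therefore isometric to a part of the standard cone of angle $2\pi|\theta|$. It is a neighborhood of the tip if $\theta > 0$, and of infinity if $\theta < 0$.

Take flat surfaces $y \in \cT(\psi_Y)$ and $z \in \cT(\psi_Z)$. Remove from $y$ the cones of a small radius $r$ around its tips. Scale $z$ down until each of its new ends contains the part of the standard cone of radius at least $r$, and remove those parts. Gluing the boundary circles isometrically gives a flat surface with the original singularities.

The gluing and the marking depend on one real twist parameter for each $c \subset \partial Y$. Twisting at $c$ through the angle $2\pi t$ changes the winding function by $\pm t\langle\,\cdot\,,c\rangle$. For any choice of twists, the winding function agrees with $\psi$ on $Y$ and on $Z$. By Mayer--Vietoris, it differs from $\psi$ by a combination of the classes $\langle\,\cdot\,,c\rangle$. So the twists that give exactly $\psi$ form a non-empty affine space. We call the resulting points of $\cT(\psi)$ the {\em $Y$-gluings}.

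\begin{lemma}\label{lem:glue}
All $Y$-gluings lie in one component $\cC(Y)$ of $\cT(\psi)$, and this component is not hyperelliptic.
\end{lemma}

\begin{proof}
Given two $Y$-gluings, join their data $(y,z)$ by a path in $\cT(\psi_Y) \times \cT(\psi_Z)$. We may decrease $r$ and the scale of $z$ continuously without leaving $\cT(\psi)$. So we may assume that they are small enough along the whole path. The admissible twists form a bundle of affine spaces over the path, and hence the two gluings are connected.

By Proposition~\ref{prop:many}, we can choose $z$ so that its underlying curve is not hyperelliptic. As the scale tends to zero, the glued curves converge to a stable curve that has this curve as a component. They are therefore eventually not hyperelliptic.
\end{proof}

\begin{lemma}\label{lem:nested}
If $M \subsetneq M'$ are regular systems with hulls $Y \subset Y'$, then $\cC(Y) = \cC(Y')$.
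\end{lemma}

\begin{proof}
The surface $\oS$ is the union of $Y$, the genus zero piece $W = Y' \smallsetminus Y$, and $Z' = \oS \smallsetminus Y'$. The piece $W$ has an infinite cone end at $c_Y$, and tips at its other boundary curves. Choose flat structures on the three pieces with winding functions given by $\psi$. Scale them by $1$, $s$ and $s^2$ for small $s$, glue them, and adjust the twists as above.

Cutting the result along $\partial Y$ at a small radius $r$ exhibits it as a $Y$-gluing. Cutting it along $\partial Y'$ at radius $rs$ exhibits it as a $Y'$-gluing.
\end{proof}

\subsection{Independence of the choices}

\begin{proposition}\label{prop:canonical}
For regular systems $M$ with $|M| = N$ or $N+1$, the component $\cC(Y)$ depends on neither $M$ nor $Y$. We denote it by $\cC_\psi$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:graph} and Lemma~\ref{lem:reservoir}, every system of size at most $N+2$ can be enlarged. In particular such regular systems exist.

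\medskip\noindent
{\bf The hull.} Let $M$ be regular with $N \leq |M| \leq N+3$. Cut $\Sigma$ along $M$, and collapse the right side of each curve to a point. Hulls become disks containing these points, and the pure surface braid group of the points acts transitively on them.

Fix a hull $Y$. By van Kampen's theorem, this group is generated by braids inside $Y$, and by pushes of a single point $c$ along loops that avoid a smaller disk $Y_0 \subset Y$ containing the other points. Any two hulls are thus joined by a sequence in which consecutive hulls contain a common hull $Y_0$ of some $M \smallsetminus \{c\}$. If this smaller system is not regular, we remove a second curve and shrink $Y_0$. Lemma~\ref{lem:nested} now shows that $\cC(Y)$ depends only on $M$. Write it as $\cC(M)$. By the same lemma, nested regular systems with sizes between $N$ and $N+3$ give the same component.

\medskip\noindent
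{\bf Non-regular systems.} Let $M$ be non-regular of size $N$. Its complement has genus $10$ and non-trivial holonomy, and $M \cup \{c\}$ is regular for every good curve $c$ of the complement. If $c$ and $c'$ are adjacent there, then $M \cup \{c,c'\}$ lies in a regular system of size at most $N+3$. By Proposition~\ref{prop:graph}, the component $\cC(M \cup \{c\})$ is independent of $c$. We define $\cC(M)$ to be this component.

\medskip\noindent
{\bf The system.} Call two systems $M_1, M_2$ of size $N$ {\em neighbors} if they lie in a system $M'$ of size $N+1$. If $M'$ is regular, then $\cC(M_1) = \cC(M') = \cC(M_2)$. Otherwise $M_1$ and $M_2$ are both regular and lie in a regular system of size $N+2$, so again $\cC(M_1) = \cC(M_2)$.

It remains to join any two systems of size $N$ by a sequence of neighbors. We show this for the systems containing a given system $M_0$, by descending induction on $|M_0|$. For $|M_0| = N-1$ it is Proposition~\ref{prop:graph} for the complement of $M_0$.

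For smaller $M_0$, choose $c \in M_1 \smallsetminus M_0$ and $c' \in M_2 \smallsetminus M_0$, and join them in the graph of the complement of $M_0$. Each edge of this path, together with $M_0$, extends to a system of size $N$. In the resulting sequence from $M_1$ to $M_2$, consecutive systems share $M_0$ and one further curve, so the induction hypothesis applies. The case $M_0 = \emptyset$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:marked}}\label{ss:marked-proof}

Forgetting a marking of order zero is a fibration of marked strata with connected fibers. So we may assume that all $m_j \neq 0$. In this proof, mapping classes may permute markings of equal order.

Suppose that $k \geq 2$. By construction $f(\cC_\psi) = \cC_{f\psi}$ for every mapping class $f$. Let $x$ lie in a non-hyperelliptic component of $\cT(\psi)$. By (K1), the images of $x$ and $\cC_\psi$ lie in the same component of the stratum. Lifting a path, we connect $x$ inside $\cT(\psi)$ to a point of $f(\cC_\psi) = \cC_{f\psi}$ for some $f$. Then $f\psi = \psi$, and therefore $x \in \cC_\psi$.

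Suppose that $k = 1$. Existence follows from (K1) and (K3). By (K1), any two non-hyperelliptic components of $\cT(\psi)$ differ by a mapping class that fixes $\psi$. By (K2), they are equal. \qed

\section{Spin structure}\label{sec:spin}

In this section we classify types up to the mapping class group, and deduce Theorem~\ref{thm:main}.

\subsection{Statements and results}

\begin{thm}\label{thm:types}
If $g$ is large in terms of $G$, then the bordism class is a bijection from the set of $\Mod$-orbits of types to $\cB(\bD)$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $k \leq |G|$, and the winding function of a type is primitive. By \eqref{equ:quotient} and Theorem~\ref{thm:marked}, the non-hyperelliptic components of $\cH(\bD)$ correspond to the $\Mod$-orbits of types. Now apply Theorem~\ref{thm:types}.

A $G$-bundle on some compact surface with boundary monodromies $c_j$ exists exactly when $c_1\cdots c_n$ is trivial in $G/[G,G]$. In that case one exists with connected total space in every genus that is large in terms of $G$. Its monodromy is part of a type, by the first paragraph of the proof of Proposition~\ref{prop:spin-type}. This gives the criterion for non-emptiness.
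\end{proof}

Theorem~\ref{thm:types} will follow from Propositions~\ref{prop:stable} and~\ref{prop:spin-type}.

\subsection{Handles}

Call a $\chi$-spin surface {\em full} if the total space of its $G$-bundle is connected. For a non-empty closed $\chi$-spin $1$-manifold $B$, let $\cS_g(B)$ be the set of full surfaces of genus $g$ with boundary $B$, up to isomorphism relative to $B$. This set is finite.

To {\em attach a handle} to a surface $F$ is to attach a three-dimensional $1$-handle to $F \times [0,1]$, extend the $\chi$-spin structure over it, and take the new upper boundary. The extension is an identification of the structures at the two feet, for which there are $2|G|$ choices.

If $F$ is full, then all choices give isomorphic surfaces. Indeed, moving one foot around a loop changes the identification by the monodromy of the loop, and rotating that foot once changes its sign. We obtain a well-defined map
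\[
\sigma: \cS_{g}(B) \to \cS_{g+1}(B),
\]
which preserves the bordism class.

\begin{lemma}\label{lem:destabilize}
For $g \geq 2|G|^2$, the map $\sigma: \cS_{g-1}(B) \to \cS_g(B)$ is surjective.
\end{lemma}

\begin{proof}
A subsurface of genus $|G|$ with one boundary circle contains based loops $a_1,\ldots,a_{|G|}$ such that every product $a_{r+1}\cdots a_s$ is homotopic to a non-separating curve. Two of the products $a_1\cdots a_s$, for $0 \leq s \leq |G|$, have the same monodromy. So the subsurface contains a non-separating curve with trivial monodromy.

In a subsurface of genus $2|G|$ we find two such curves, and join them by a pair of pants. All three boundary curves are non-separating. The $G$-bundle is trivial on the pair of pants, which thus carries an ordinary spin structure. An even number of its boundary circles are non-bounding, so the structure on at least one of them extends over a disk.

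A full surface of genus at least $2|G|^2$ therefore contains $|G|$ disjoint curves of this kind with connected complement. Do surgery on all of them, and reattach the handles one at a time. The number of components of the $G$-bundle drops at most $|G|-1$ times. So some handle causes no drop, and omitting that handle leaves a full surface.
\end{proof}

\begin{lemma}\label{lem:pants}
Let $\Pi$ be a $\chi$-spin pair of pants from a circle $B_0$ to $B_1 \sqcup B_2$. For $g \geq 2|G|^2 + |G|$ and any $B'$, gluing on $\Pi$ is a surjection
\[
\cS_g(B_0 \sqcup B') \to \cS_g(B_1 \sqcup B_2 \sqcup B').
\]
\end{lemma}

\begin{proof}
The surface $\Pi$ is a neighborhood of $B_1 \cup B_2$ and an arc between them. It is determined by one of $2|G|$ possible structures along the arc.

By Lemma~\ref{lem:destabilize}, a given surface has the form $\sigma^{|G|+1}F$, and we may attach the handles to $F$ as we please. Attach $|G|$ of them in a small disk, in such a way that the $G$-bundle becomes connected over the resulting subsurface. Take an arc from $B_1$ to $B_2$ that avoids this disk, and route it over the last handle. Choose the structure on that handle so that the arc determines $\Pi$. The complement of $\Pi$ is then full.
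\end{proof}

\subsection{Stable classification}

\begin{proposition}\label{prop:stable}
If $g$ is large in terms of $G$, then for every $B$ the set $\cS_g(B)$ maps bijectively to the set of bordism classes of $\chi$-spin surfaces with boundary $B$.
\end{proposition}

\begin{proof}
Attaching handles makes any surface full. Together with Lemma~\ref{lem:destabilize}, this proves surjectivity.

Suppose that $F, F' \in \cS_g(B)$ are bordant. We may take the bordism to be connected. It then has a handle decomposition in which $1$-handles are followed by $2$-handles, with no other handles. The middle surface is obtained by attaching handles to $F$, and also by attaching handles to $F'$. Hence $\sigma^rF = \sigma^rF'$ for some $r$.

By Lemma~\ref{lem:destabilize}, the finite numbers $|\cS_g(B)|$ are eventually non-increasing. So $\sigma$ is bijective for all large $g$, and then $F = F'$. There are only finitely many characters $\chi$ and $\chi$-spin circles. Thus for connected $B$, the bound on $g$ depends only on $G$.

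For general $B$, use induction on the number of circles. Gluing on a pair of pants is surjective on the sets $\cS_g$ by Lemma~\ref{lem:pants}. On bordism classes it is a map of $\Omega^\chi(G)$-torsors, hence bijective. So injectivity passes from $B_0 \sqcup B'$ to $B_1 \sqcup B_2 \sqcup B'$ with the same bound on $g$.
\end{proof}

\subsection{From spin structures to types}

\begin{proposition}\label{prop:spin-type}
For $g > 2|G|^2$, the $\Mod$-orbits of types correspond bijectively to the isomorphism classes of full $\chi$-spin surfaces of genus $g$ with $n$ labeled boundary circles, the $j$-th of which is isomorphic to $S_j$.
\end{proposition}

\begin{proof}
Consider such a surface, with monodromy $\rho$. For any $\psi_0 \in \cW$, the character $(\chi\circ\rho)\, e^{-2\pi i\psi_0}$ is trivial on the boundary, so it lifts to $H^1(\oS;\RR)$. Hence there is a type $(\psi,\rho)$.

The spin structure of this type differs from the given one by a class in $H^1(\Sigma;\ZZ/2)$. An automorphism of the $G$-bundle on a circle acts on $L$ by a constant, so it cannot exchange the two spin structures on that circle. The difference class therefore vanishes on the boundary, and lies in $H^1(\oS;\ZZ/2)$. Adding an integral lift of it to $\psi$ proves surjectivity.

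For injectivity, we may assume that two types have the same $\rho$ and the same spin structure. Their winding functions then differ by an element of $2H^1(\oS;\ZZ)$.

By Lemma~\ref{lem:destabilize}, there are two disjoint one-holed tori in $\Sigma$ on which $\rho$ is trivial. Let $H$ be one of them, and let $c$ be a curve disjoint from $H$. Let $c'$ be a band sum of $c$ with $\partial H$, so that $c$ and $c'$ cobound a subsurface of genus one containing $H$. The map $T_cT_{c'}^{-1}$ becomes homotopic to the identity when $H$ is collapsed, so it preserves $\rho$ up to conjugation. By (W1) and (W2), it translates $\cW$ by $\pm2\langle\,\cdot\,,c\rangle$. For the two choices of $H$, the curves $c$ together generate $H_1(\oS;\ZZ)$. So every translation in $2H^1(\oS;\ZZ)$ is realized.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:types}]
By Proposition~\ref{prop:spin-type}, the set of orbits is the quotient of $\cS_g(\bigsqcup S_j)$ by the automorphisms of the circles $S_j$. Changing a boundary identification by an automorphism changes the relative bordism class by the class of its mapping torus, up to sign. The theorem now follows from Proposition~\ref{prop:stable} and the definition of $I$.
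\end{proof}

\subsection{The bordism group and examples}\label{ss:examples}

Let $w \in H^2(G;\ZZ/2)$ be the reduction of $c_1(\chi)$. It vanishes exactly when $\chi$ is the square of a character. Put
\[
E = \{\epsilon \in H^1(G;\ZZ/2) \mid \epsilon \cup w \text{ vanishes on } H_3(G;\ZZ)\}.
\]

\begin{proposition}\label{prop:order}
The order of $\Omega^\chi(G)$ is $|H_2(G;\ZZ)|\cdot|E|$ if $w \neq 0$, and twice this number if $w = 0$.
\end{proposition}

\begin{proof}
Use the Atiyah--Hirzebruch spectral sequence $E^2_{p,q} = H_p(G;\Omega_q^{\mathrm{Spin}})$. The differentials $d_2$ leaving the rows $q = 0,1$ are dual to $x \mapsto \mathrm{Sq}^2x + x \cup w$, preceded by reduction modulo $2$ when $q=0$ (\cite{Teichner}).

Since $c_1(\chi)$ is torsion, $w$ vanishes on $H_2(G;\ZZ)$. So all of $E^2_{2,0}$ survives. The group $E^\infty_{1,1}$ is dual to $E$. If $w \neq 0$, then $d_2$ kills $E^2_{0,2} = \ZZ/2$. If $w = 0$, then $\Omega^\chi(G) \cong \Omega_2^{\mathrm{Spin}}(BG)$, and this term splits off.
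\end{proof}

In the examples, $g \geq g_0(G)$, and we count only non-hyperelliptic components.

\begin{example}
Suppose that all $c_j = 1$ and all $m_j$ are divisible by $2k$. Then $S_j$ bounds a disk over which its automorphisms extend. So $I = 0$, and there are $|\Omega^\chi(G)|$ components. For $\chi = 1$ this is the formula in Section~\ref{ss:intro-bordism}. For $G = \ZZ/4$ and $\chi$ of order two, it gives four components, all lying over a single component of a stratum of quadratic differentials.
\end{example}

\begin{example}
Let $G$ be the symmetric group on three letters and $\chi = 1$. Suppose that all $c_j$ are $3$-cycles and that $m_1$ is odd. The group $\Omega^\chi(G)$ has order four, and its elements are detected by the Arf invariants of the spin structure and of its twist by the sign character. The centralizer of a $3$-cycle lies in the kernel of the sign, so these two invariants agree on the generators of $I$. Since $S_1$ has the non-bounding spin structure, $I$ has order two.

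There are thus two components, although the odd zero prevents the usual spin parity from being defined. They are distinguished by Mumford's Prym parity. Indeed, on the \'etale double cover $X/A_3 \to C$, let $y_j$ be the point over $p_j$ at which $X \to X/A_3$ has local monodromy $(123)$. The norm of $\sum m_jy_j$ is canonical, so $h^0(\sum m_jy_j)$ modulo $2$ is a deformation invariant (\cite{Mumford}). We can invert the monodromy at $p_1$ and restore the surface relation by changing the monodromy on one handle within its $A_3$-cosets. This replaces $y_1$ by its conjugate, which reverses the parity by \cite{Mumford}.
\end{example}

\section{Log twisted eigenforms}\label{sec:log}

In this section we extend the bordism class to the boundary. We assume that all $m_j > -k$.

\subsection{Statements and results}

Let $\cA$ be the stack of connected admissible $G$-covers $X \to C$ of stable $n$-marked curves of genus $g$, with local monodromies $c_j$. It is smooth with normal crossings boundary (\cite{ACV}). We give it the divisorial log structure. Then $X$ and $C$ are log curves over $\cA$, and $X \to C$ is a Kummer \'etale $G$-cover. Let $e_j$ be the order of an element of $c_j$.

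\begin{definition}
A {\em log twisted eigenform} over a log scheme $T$ consists of a morphism $T \to \cA$ and a log twisted differential $\eta$ on $X_T$ in the sense of \cite{CC}, such that
\begin{enumerate}
\item $\eta$ has contact order $e_j\theta_j - 1$ at the points over $p_j$;
\item $x^*\eta = \chi(x)\,\eta$ for all $x \in G$.
\end{enumerate}
These objects form a category $\cH^\dagger(\bD)$ fibered over log schemes of finite type.
\end{definition}

\begin{thm}\label{thm:log}
A log twisted eigenform over $T$ determines a locally constant function from $T(\CC)$ to the set of $\Mod$-orbits of types. This function is compatible with pull-back, and on $\cH(\bD)$ it is the type of the eigenform.
\end{thm}

Composing with the bordism class and applying Theorem~\ref{thm:main}, we obtain Theorem~\ref{thm:intro-log}.

\subsection{Kato--Nakayama spaces}

For a log scheme $T$, let $\tau: T^{\log} \to T(\CC)$ be its Kato--Nakayama space (\cite{KN}). The map $\tau$ is proper and surjective, and its fibers are compact tori. Each section of $\mathcal{M}_T^{gp}$ has an argument, which is a continuous circle-valued function on $T^{\log}$. For a unit $u$ the argument is $u/|u|$.

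We work in local charts of $\cA$. The space $\cA^{\log}$ is a manifold with boundary, whose interior is the locus of smooth covers. The map $C^{\log} \to \cA^{\log}$ is a fiber bundle with fiber $\Sigma$ (\cite[Theorem 5.1]{NO}), and $X^{\log} \to C^{\log}$ is a principal $G$-bundle. Let $L$ be the associated line bundle, and put
\[
\Lambda = \tau^*\omega_{C/\cA}\big(\textstyle\sum p_j\big) \otimes L .
\]

By local triviality, the homotopy classes of trivializations of $\Lambda$ on the fibers form a covering space $\cF \to \cA^{\log}$. Over the interior, such a trivialization is an isomorphism $T\Sigma \cong L$. So a point of $\cF$ over the interior determines an orbit of pairs $(\psi,\rho)$, with unrestricted boundary values of $\psi$. This orbit is locally constant. Since $\cF$ is a manifold with boundary, the orbit extends uniquely to a locally constant function on all of $\cF$.

\subsection{Deformation invariance}

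\begin{proof}[Proof of Theorem~\ref{thm:log}]
The log twisted differential $\eta$ is a section of the total space of $\omega_{X_T/T}$, which carries the log structure of its zero section. For each local generator of $\omega_{X_T/T}$, the corresponding fiber coordinate pulls back under $\eta$ to a section of $\mathcal{M}_{X_T}$. These sections transform by the transition functions of the bundle.

Near a marking with local coordinate $v$, multiply this section by $v$. We obtain the coefficients of $\eta$ with respect to local generators of the logarithmic dualizing sheaf, again as sections of $\mathcal{M}_{X_T}$. Their arguments trivialize the circle bundle of this sheaf on $X_T^{\log}$, even where the underlying differential vanishes identically. By condition (2), this trivialization descends to one of the circle bundle of $\Lambda$ on $C_T^{\log}$. We thus obtain a continuous map $T^{\log} \to \cF$.

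By condition (1), the coefficient of $dv/v$ at a point over $p_j$ is the product of $v^{e_j\theta_j}$, a unit, and a section pulled back from the base. Its argument has degree $e_j\theta_j$ along the boundary circle. So $\psi$ has the value $\theta_j$ around $p_j$, and each point of $T^{\log}$ determines an orbit of types.

This orbit is locally constant on $T^{\log}$. The map $\tau$ is proper with connected fibers, so the orbit descends to a locally constant function on $T(\CC)$. The construction commutes with pull-back, and for an ordinary eigenform it recovers the isomorphism $T\Sigma \cong L$ up to homotopy. This finishes the proof.
\end{proof}

\begin{thebibliography}{ACMSS}

\bibitem[AA]{AA} P.~Apisa and J.~Aygun, \emph{Components of strata of $k$-differentials and their orbit closures}, arXiv:2604.26177.

\bibitem[ACMSS]{ACMSS} D.~Aulicino, A.~Calderon, C.~Matheus, N.~Salter, and M.~Schmoll, \emph{Siegel--Veech constants for cyclic covers of generic translation surfaces}, arXiv:2409.06600.

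\bibitem[ACV]{ACV} D.~Abramovich, A.~Corti, and A.~Vistoli, \emph{Twisted bundles and admissible covers}, Comm. Algebra \textbf{31} (2003).

\bibitem[BCGGM]{BCGGM} M.~Bainbridge, D.~Chen, Q.~Gendron, S.~Grushevsky, and M.~M\"oller, \emph{Strata of $k$-differentials}, Algebr. Geom. \textbf{6} (2019).

\bibitem[CC]{CC} D.~Chen and Q.~Chen, \emph{Spin and hyperelliptic structures of log twisted differentials}, Selecta Math. \textbf{25} (2019).

\bibitem[CG]{CG} D.~Chen and Q.~Gendron, \emph{Towards a classification of connected components of the strata of $k$-differentials}, Doc. Math. \textbf{27} (2022).

\bibitem[CLP]{CLP} F.~Catanese, M.~L\"onne, and F.~Perroni, \emph{Genus stabilization for the components of moduli spaces of curves with symmetries}, Algebr. Geom. \textbf{3} (2016).

\bibitem[CS]{CS} A.~Calderon and N.~Salter, \emph{Framed mapping class groups and the monodromy of strata of abelian differentials}, J. Eur. Math. Soc. \textbf{25} (2023).

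\bibitem[DL]{DL} I.~Dolgachev and A.~Libgober, \emph{On the fundamental group of the complement to a discriminant variety}, Lecture Notes in Math. \textbf{862}, Springer, 1981.

\bibitem[DT]{DT} N.~Dunfield and W.~Thurston, \emph{Finite covers of random $3$-manifolds}, Invent. Math. \textbf{166} (2006).

\bibitem[FM]{FM} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[HJ]{HJ} S.~Humphries and D.~Johnson, \emph{A generalization of winding number functions on surfaces}, Proc. London Math. Soc. \textbf{58} (1989).

\bibitem[HV]{HV} A.~Hatcher and K.~Vogtmann, \emph{Tethers and homology stability for surfaces}, Algebr. Geom. Topol. \textbf{17} (2017).

\bibitem[Ka]{Kawazumi} N.~Kawazumi, \emph{The mapping class group orbits in the framings of compact surfaces}, Q. J. Math. \textbf{69} (2018).

\bibitem[KN]{KN} K.~Kato and C.~Nakayama, \emph{Log Betti cohomology, log \'etale cohomology, and log de Rham cohomology of log schemes over $\CC$}, Kodai Math. J. \textbf{22} (1999).

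\bibitem[KZ]{KZ} M.~Kontsevich and A.~Zorich, \emph{Connected components of the moduli spaces of Abelian differentials with prescribed singularities}, Invent. Math. \textbf{153} (2003).

\bibitem[La]{Lanneau} E.~Lanneau, \emph{Connected components of the strata of the moduli spaces of quadratic differentials}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{41} (2008).

\bibitem[Li]{Livingston} C.~Livingston, \emph{Stabilizing surface symmetries}, Michigan Math. J. \textbf{32} (1985).

\bibitem[Mu]{Mumford} D.~Mumford, \emph{Theta characteristics of an algebraic curve}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{4} (1971).

\bibitem[NO]{NO} C.~Nakayama and A.~Ogus, \emph{Relative rounding in toric and logarithmic geometry}, Geom. Topol. \textbf{14} (2010).

\bibitem[No]{Nori} M.~Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{16} (1983).

\bibitem[Pu]{Putman} A.~Putman, \emph{Partial Torelli groups and homological stability}, Algebr. Geom. Topol. \textbf{23} (2023).

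\bibitem[RW]{RW} O.~Randal-Williams, \emph{Homology of the moduli spaces and mapping class groups of framed, $r$-Spin and Pin surfaces}, J. Topol. \textbf{7} (2014).

\bibitem[Sa]{Samperton} E.~Samperton, \emph{Schur-type invariants of branched $G$-covers of surfaces}, arXiv:1709.03182.

\bibitem[Te]{Teichner} P.~Teichner, \emph{On the signature of four-manifolds with universal covering spin}, Math. Ann. \textbf{295} (1993).

\bibitem[Wa]{Walker} K.~Walker, \emph{Connected components of the strata of quadratic differentials over the Teichm\"uller space}, Geom. Dedicata \textbf{142} (2009).

\end{thebibliography}

\end{document}
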